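\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\cl}{cl}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
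\newcommand{\ft}{\mathfrak t}

\begin{document}

\title{Exotic 3-balls in rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge 3$ the unknotted 2-sphere in $\CP\# n\CPb$ bounds infinitely many smooth 3-balls that, relative to their boundary, are topologically isotopic but pairwise not smoothly isotopic. They are images of the standard ball under an infinite linearly independent family of topologically trivial diffeomorphisms. These are built from two reflections and a trefoil. They are detected by a 1-parameter Seiberg--Witten count, which the Rohlin invariant of the Poincar\'e sphere forces to be nonzero. We also obtain exotic non-separating 3-spheres and exotic loops of unknots. The corresponding problem in $S^4$ remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The subject of this paper is 3-balls that are knotted smoothly but not topologically. Let $M$ be a closed connected 4-manifold, let $\Delta_0$ be a flat 3-ball in a coordinate chart, and let $U=\partial\Delta_0$. A 3-ball with boundary $U$ is \emph{knotted} if no isotopy fixing $U$ takes it to $\Delta_0$. A knotted ball is \emph{exotic} if some ambient topological isotopy fixing $U$ does take it to $\Delta_0$. Manifolds, embeddings and isotopies are smooth except where they are called topological.

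Budney and Gabai \cite{BG} discovered knotted 3-balls in $S^4$. They later showed that their examples are also topologically knotted \cite{BG2}, so these balls are not exotic. It is the exotic ones that bear on the smooth Sch\"onflies problem, since a counterexample would give an exotic 3-ball in $S^4$ (Proposition \ref{schoenflies}). We show that exotic 3-balls exist as soon as four projective planes are summed to $S^4$.

\begin{theorem}\label{main}
Let $M=\CP\# n\CPb$ with $n\ge 3$. Then $U$ bounds infinitely many exotic 3-balls in $M$, no two of which are isotopic fixing $U$.

More precisely, there are diffeomorphisms $f_k$ of $M$, $k\in\BZ$, that are the identity on a tubular neighborhood $N(U)$ and have the following properties.
\begin{enumerate}
\item Each $f_k$ is topologically isotopic to the identity, fixing $N(U)$.
\item If $w$ and $w'$ are words in the $f_k$ and $w(\Delta_0)$ is isotopic to $w'(\Delta_0)$ fixing $U$, then every $f_k$ has the same exponent sum in $w$ as in $w'$.
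\end{enumerate}
\end{theorem}

This falls short of the question that motivates it. We do not find an exotic 3-ball in $S^4$ and we do not settle the Sch\"onflies problem. In fact our invariant vanishes on all diffeomorphisms that come from $S^4$; see Remark \ref{blind}.

Surgery on $U$ turns $M$ into $X=M\#(S^1\times S^3)$ and $\Delta_0$ into a non-separating 3-sphere. The manifold $X$ contains two homologous 2-spheres of square zero. Up to blow-ups, surgery on one gives $S^1\times S^3$ and surgery on the other gives the product of $S^1$ with the Poincar\'e sphere. We tube an exceptional sphere to each of the two and let $f_0$ be the quotient of the resulting reflections. To prove that $f_0$ is nontrivial we count monopoles along a path between two metrics, one stretched along each sphere. This gives an integer $m(a)$ for each member of a sequence of spin$^c$ structures indexed by $a\in\BZ$, and the invariants of $f_0$ are the differences $m(a)-m(a-1)$. An energy estimate shows that $m(a)=0$ for $a\gg0$, while index theory shows that $m(a)$ is odd for $a\ll 0$. Hence some difference is nonzero. The argument uses neither an exotic 4-manifold nor a nonlinear gluing theorem.

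The closest earlier work is Ruberman's. He introduced the 1-parameter invariants \cite{Ru1} and applied them to products of reflections on $Z\#\CP\#2\CPb$, with $Z$ running over an exotic pair \cite{Ru2}. He also had the idea of summing over an orbit of spin$^c$ structures \cite{Ru3}. We replace the exotic pair by the two products above. Surgery on a circle in the second product is Scharlemann's construction \cite{Sc}. Akbulut \cite{Ak} showed that its spin version is standard; we need only the elementary non-spin version. The index that we compute is an analogue of the correction term of Mrowka, Ruberman and Saveliev \cite{MRS}. Stretching along a surface to empty the moduli space goes back to Kronheimer and Mrowka \cite{KM1} and was used in families by Konno \cite{Ko}.

Exotic submanifolds of codimension one, including 3-spheres, were constructed in \cite{IKMT} and \cite{KMT}, but we know of no earlier exotic 3-ball in a rational surface. Kang, Park and Taniguchi \cite{KPT} have found an exotic diffeomorphism of $S^4$, and another has been announced by Gabai, Gay and Hartman \cite{GGH}. Such a diffeomorphism can be supported in a 4-ball that misses $\Delta_0$, so it does not by itself produce a knotted ball. Whether $\CP$ or $S^2\times S^2$ has an exotic diffeomorphism is a question in \cite{KPT}; see \cite{BT} for manifolds with $b^+=2$.

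We construct the diffeomorphisms in \S\ref{spheres} and prove them topologically trivial in \S\ref{top}. The invariant is defined in \S\ref{invariant}. In \S\ref{stretch} its value on $f_0$ is written as a difference, and \S\ref{wall} contains the index computation. The proof of Theorem \ref{main} is completed in \S\ref{balls}. Two more consequences are in \S\ref{apps}, and open problems are in \S\ref{questions}.

\section{Spheres and reflections from knot traces}\label{spheres}

Fix $n\ge3$. Let $O\subset S^3$ be the unknot and $K\subset S^3$ the right-handed trefoil, and let $*\in S^3$ be a point on neither. The letter $J$ stands for either knot.

\begin{construction}
Let $W_J$ be $S^3\times[0,1]$ with a 2-handle attached along $J\times 1$ with framing $+1$. It is a simply connected cobordism from $S^3$ to a homology sphere $Y_J$. Here $Y_O$ is $S^3$ and $Y_K$ is the Poincar\'e sphere. Let $D_J\subset W_J$ be the union of $J\times[0,1]$ and the core of the handle. Put
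$$Q_J=W_J\cup_{Y_J}\overline W_J .$$
Orient $D_J$ and its mirror image $\overline D_J$ so that they induce opposite orientations on $J$. The boundary components of $Q_J$ are 3-spheres, so these discs determine classes $x_J,y_J\in H_2(Q_J)$. They form an orthogonal basis with $x_J^2=1$ and $y_J^2=-1$. Choose an arc in $W_J\setminus D_J$ that starts vertically at $(*,0)$ and ends on $Y_J$, and let $\alpha_J\subset Q_J$ be its double.
\end{construction}

\begin{lemma}\label{identify}
There is a diffeomorphism $Q_K\to Q_O$ that is the identity near both boundary spheres and takes $x_K,y_K,\alpha_K$ to $x_O,y_O,\alpha_O$.
\end{lemma}

\begin{proof}
Capping off $Q_J$ with two balls gives the double of the $+1$-trace of $J$. Its Kirby diagram is $J$ together with a 0-framed meridian. Slides over the meridian unknot $J$, so the double is $\CP\#\CPb$ for both knots \cite[\S5.1]{GS}. In this manifold the classes of square $1$ and of square $-1$ are each unique up to sign, and complex conjugation on the summands realizes all sign changes. So an orientation preserving diffeomorphism between the two doubles can be chosen to match the bases. By the disc theorem \cite{Pa} it can be isotoped to be the identity near both caps. Finally, two arcs in a simply connected 4-manifold that agree near their ends are isotopic relative to those ends.
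\end{proof}

We use this diffeomorphism to identify $Q_K$ with $Q_O$, and write $Q,x,y,\alpha$.

\begin{construction}\label{X}
Let $H$ be $S^3\times[0,1]$ blown up at $n-1$ interior points that lie off $(O\cup K\cup\{*\})\times[0,1]$. Let $E_1,\dots,E_{n-1}$ be the exceptional spheres and $e_1,\dots,e_{n-1}$ their classes. Glue $H$ to $Q$ along both boundary spheres to form a closed oriented manifold $X$. Call the gluing spheres $\Sigma$ and $\Sigma'$, so that going once around $X$ one meets
$$\Sigma,\quad W_J,\quad Y_J,\quad \overline W_J,\quad \Sigma',\quad H$$
in this order. Define a circle and a 2-sphere in $X$ by
$$C=\alpha\cup(\{*\}\times[0,1]),\qquad S_J=D_J\cup (J\times[0,1])\cup\overline D_J .$$
\end{construction}

The circle $C$ meets each of $\Sigma,\Sigma',Y_O,Y_K$ once, transversely. The sphere $S_J$ misses $C$, $Y_J$ and the $E_i$. The classes $x,y,e_1,\dots,e_{n-1}$ are an orthogonal basis of $H_2(X)$, and both $S_O$ and $S_K$ represent
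$$v=x+y,\qquad v^2=0 .$$

Cutting $X$ along $\Sigma$ leaves $M=\CP\#n\CPb$ with two balls removed. Therefore
$$(X,\Sigma,C)\cong \bigl(M\#(S^1\times S^3),\ \{1\}\times S^3,\ S^1\times\{\mathrm{pt}\}\bigr).$$
Let $N(C)$ be a thin tubular neighborhood and put $V=X\setminus\inte N(C)$. Then $V$ is identified with $M\setminus\inte N(U)$, and $\Sigma\cap V$ with $\Delta_0\cap V$. A diffeomorphism of $V$ that is the identity near $\partial V$ will be regarded as a diffeomorphism of $X$ or of $M$, as needed.

\begin{lemma}\label{surgery}
$X$ is obtained from $S^1\times Y_J$ by a surgery on a circle and $n-1$ blow-ups. The belt sphere of the surgery is $S_J$, and $Y_J\subset X$ is an untouched fiber of $S^1\times Y_J$.
\end{lemma}

\begin{proof}
Before the blow-ups, $X$ is the double $\partial(W_J\times I)$. Turned upside down, $W_J$ is $Y_J\times I$ with a 2-handle whose cocore is $D_J$. So $W_J\times I$ is $Y_J\times I^2$ with a 5-dimensional 2-handle whose belt sphere is $\partial(D_J\times I)=S_J$.
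\end{proof}

A tubular neighborhood of a sphere $F$ of square $-1$ is a punctured $\CPb$. Complex conjugation, isotoped to be the identity near the boundary, gives a diffeomorphism supported in this neighborhood. We call it the \emph{reflection} in $F$. It acts on $H_2$ by $z\mapsto z+2(z\cdot F)[F]$ and acts trivially on the other homology groups.

\begin{construction}\label{diffeos}
Fix a thin tubular neighborhood $N(S_J)$. Tube $E_1$ to a parallel copy of $S_J$ to get a sphere $F_J$ in the class $v+e_1$ that is disjoint from $N(S_J)\cup Y_J\cup N(C)$. Let $r_J$ be the reflection in $F_J$ and $\rho$ the reflection in $E_1$, both with thin supports. Put
$$t_J=r_J\rho,\qquad f=t_Kt_O^{-1}=r_Kr_O^{-1},\qquad f_k=t_O^k\,f\,t_O^{-k}.$$
\end{construction}

All of these maps are supported in $\inte V$. The map $t_J$ is the identity on $N(S_J)$, and $r_J$ is the identity near $Y_J$. Since $[F_K]=[F_O]$, the $f_k$ act trivially on $H_*(X)$.

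\section{Topological isotopies}\label{top}

We need the following case of a theorem of Orson and Powell. It extends the theorem of Perron and Quinn for closed manifolds; see also \cite{GGHKP}.

\begin{theorem}[{\cite[Theorem A]{OP}}]\label{OP}
Let $R$ be a compact simply connected 4-manifold whose boundary is an integral homology sphere. Then the action on homology is an isomorphism from $\pi_0\Homeo(R\fix\partial)$ to the isometry group of the intersection form of $R$.
\end{theorem}

\begin{proposition}\label{toptrivial}
Each $f_k$ is trivial in $\pi_0\Homeo(V\fix\partial)$.
\end{proposition}

\begin{proof}
It suffices to show that $r_K$ and $r_O$ give the same class. Let $Y$ be any one of $\Sigma,\Sigma',Y_O,Y_K$. Cutting $V$ along $Y\cap V$ gives a simply connected manifold with boundary $Y\#\overline Y$, whose second homology maps isomorphically to $H_2(X)$. By Theorem \ref{OP}, for each isometry $u$ of $H_2(X)$ there is a unique class
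$$[u]_Y\in\pi_0\Homeo(V\fix\partial)$$
that induces $u$ and has a representative fixing $Y\cap V$ pointwise and preserving its sides. The assignment $u\mapsto[u]_Y$ is a homomorphism.

Suppose that $u$ fixes $y$. Then it restricts to an isometry of $y^\perp=H_2(H\cup W_J)$. Theorem \ref{OP} applies to $(H\cup W_J)\cap V$ and realizes $u$ by a homeomorphism supported between $\Sigma'$ and $Y_J$. Hence $[u]_{Y_J}=[u]_{\Sigma'}$. In the same way, if $u$ fixes $x$ then the region $\overline W_J\cup H$ shows that $[u]_{Y_J}=[u]_\Sigma$. In neither case does the right side depend on $J$. Therefore $[u]_{Y_K}=[u]_{Y_O}$ whenever $u$ is a product of isometries, each of which fixes $x$ or $y$.

Let $u$ be the reflection in $x+y+e_1$, so that $r_J$ represents $[u]_{Y_J}$. The class $e_2$ exists because $n\ge3$. The transposition of $y$ and $e_2$ fixes $x$. It conjugates $u$ to the reflection in $x+e_1+e_2$, which fixes $y$. So $u$ is a product of the required kind.
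\end{proof}

\section{1-parameter invariants}\label{invariant}

We identify $H_2(X)$ with $H^2(X)$. This group is torsion free, so a spin$^c$ structure is determined by its first Chern class. For $a\in\BZ$ put
$$c_a=(2a+1)v+e_1+\dots+e_{n-1}.$$
This class is characteristic and satisfies
$$c_a\cdot v=0,\qquad c_a^2=1-n=\sigma(X),\qquad (t_J)_*c_a=c_{a+1}.$$
For the last equation, $\rho$ changes the sign of $e_1$ and then $r_J$ adds $2(v+e_1)$. By the middle equation the Dirac operator has index $0$. Since $b_1(X)=b^+(X)=1$, the Seiberg--Witten moduli space has expected dimension $-1$.

Let $\mathcal C$ be the component of $\{z\in H^2(X;\BR):z^2>0\}$ that contains $x$. A class $z$ of positive square lies in $\mathcal C$ if $z\cdot v>0$ and in $-\mathcal C$ if $z\cdot v<0$. The cone $\mathcal C$ and an orientation of $C$ give a homology orientation of $X$. Reflections in spheres of square $-1$ preserve both.

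A \emph{parameter} is a pair $p=(g,\eta)$ of a metric and a real self-dual 2-form. The equations for $p$ and $c_a$ are
$$D_A\phi=0,\qquad \cl(F_A^+-i\eta)=(\phi\phi^*)_0 ,$$
where $A$ is a connection on the determinant line and $\cl$ is Clifford multiplication. Let $\omega_g$ be the self-dual harmonic form with $L^2$ norm $1$ and class in $\mathcal C$. Reducible solutions exist exactly when
$$2\pi c_a\cdot[\omega_g]+\int_X\eta\wedge\omega_g=0 .$$
This condition defines the \emph{wall}. Its complement consists of two contractible \emph{chambers} $\Pi_a^+$ and $\Pi_a^-$, labeled by the sign of the left side.

Call a parameter \emph{empty} if the equations have no solution. Generic parameters are empty. If $p$ and $q$ are empty and lie in one chamber, then a generic path from $p$ to $q$ in that chamber carries finitely many solutions up to gauge. Let $\sw_a(p,q)\in\BZ$ be their signed count. The usual transversality and compactness theorems show that it is independent of the path, and that
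$$\sw_a(p,q)+\sw_a(q,q')=\sw_a(p,q').$$
If $\psi$ is an orientation preserving diffeomorphism that preserves $\mathcal C$, acts trivially on $H^1(X)$ and takes $c_a$ to $c_b$, then $\sw_b(\psi_*p,\psi_*q)=\sw_a(p,q)$. See \cite{Ru1}, \cite{Ru3} and \cite{LL}.

\begin{definition}
Let $\Gamma\subset\pi_0\Diff(X)$ be the subgroup that acts trivially on $H_*(X)$. For $\psi\in\Gamma$ put
$$\Phi_a(\psi)=\sw_a(p,\psi_*p),$$
where $p\in\Pi_a^+$ is any empty parameter.
\end{definition}

By the properties just listed, $\Phi_a:\Gamma\to\BZ$ is a well defined homomorphism and
\begin{equation}\label{shift}
\Phi_a(f_k)=\Phi_{a-k}(f).
\end{equation}

Write $s_g$ for the scalar curvature and $|\eta|$ for the pointwise operator norm of $\cl(\eta)$ on positive spinors. Norms $\|\cdot\|$ are $L^2$ norms. Call $(g,\eta)$ \emph{positive} on a subset of $X$ if $s_g>2|\eta|$ there. Put
$$\mathcal E(g,\eta)=\int_X\max\bigl(0,\,2|\eta|-s_g\bigr)^2 .$$

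\begin{lemma}\label{estimate}
Every solution satisfies $\int_X|\phi|^4\le\mathcal E(g,\eta)$. In particular, a parameter that is positive on $X$ has no irreducible solution.

Suppose that $\eta=\theta^+$ for a closed 2-form $\theta$. Put $\Omega=iF_A+\theta$ and $z=[\Omega]=2\pi c_a+[\theta]$. Then, for a universal constant $\kappa$,
$$z^2\le\kappa\,\mathcal E(g,\eta)\qquad\text{and}\qquad \|\Omega\|^2\le 2\kappa\,\mathcal E(g,\eta)-z^2 .$$
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula $D_A^*D_A=\nabla_A^*\nabla_A+\frac14s_g+\frac12\cl(F_A^+)$ gives
\begin{equation}\label{weitz}
\int_X 4|\nabla_A\phi|^2+|\phi|^4+(s_g-2|\eta|)|\phi|^2\le0 .
\end{equation}
The first assertion follows by the Cauchy--Schwarz inequality. By the curvature equation, $\|\Omega^+\|^2$ is a universal multiple of $\int|\phi|^4$. Now use $z^2=\|\Omega^+\|^2-\|\Omega^-\|^2$.
\end{proof}

\begin{proposition}\label{stabilizer}
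If $\psi\in\Gamma$ and $\psi(\Sigma)$ is isotopic to $\Sigma$, then $\Phi_a(\psi)=0$ for all $a$.
\end{proposition}

\begin{proof}
After an isotopy $\psi(\Sigma)=\Sigma$. Since $\psi\in\Gamma$, it preserves the orientation and the sides of $\Sigma$. By Cerf's theorem \cite{Ce} we may assume that $\psi$ is the identity on a collar of $\Sigma$.

Choose a metric $g_0$ that is a round cylinder on the collar. Choose a closed 2-form $\theta_0$ that vanishes on the collar and has $z=2\pi c_a+[\theta_0]\in\mathcal C$. Let $(g_t,\theta_t)$ be the linear path from $(g_0,\theta_0)$ to its image under $\psi$. We use the parameters $(g_t,\theta_t^++\nu_t)$, where $\nu_t$ is supported off the collar, $\nu_1=\psi_*\nu_0$ and $\|\nu_t\|^2<z^2$. For every metric $g$ we have $z\cdot[\omega_g]\ge\sqrt{z^2}$. So the path lies in $\Pi_a^+$ whatever the length of the collar, and it can be used to compute $\Phi_a(\psi)$.

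Let $\hat X$ be $X\setminus\Sigma$ with two infinite cylindrical ends. We use the standard theory for round $S^3$ ends \cite[\S24]{KM2}, \cite[Chapter 4]{Ni}. Solutions of finite energy on $\hat X$ decay exponentially to the trivial solution, and their moduli space has the same expected dimension as that of the capped off manifold $M$. This dimension is $-2$. So for generic $\nu_t$ there is no irreducible solution on $\hat X$ for any $t$. For a reducible one, $\Omega=iF_A+\theta_t$ would satisfy $z^2=\int\Omega\wedge\Omega\le\|\Omega^+\|^2=\|\nu_t\|^2$, which is false.

By \eqref{weitz} and the argument of Lemma \ref{estimate}, the energy of a solution on $X$ is bounded independently of $t$ and of the length of the collar. If there were solutions for arbitrarily long collars, a subsequence would converge on compact sets to a solution of finite energy on $\hat X$. Hence for a long collar the whole path is empty.
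\end{proof}

\section{Stretching along a sphere}\label{stretch}

Let $S\subset X$ be an embedded sphere representing $v$. A \emph{neck} for $S$ is a region $[0,1]\times S^1\times S^2$ inside a tubular neighborhood $D^2\times S^2$ of $S$, where $[0,1]\times S^1$ is an annulus around the center of $D^2$. It comes with a product metric in which $S^2$ is round. Fix a neck.

\begin{definition}
A pair $(g,\theta)$ of a metric and a closed 2-form is \emph{adapted} to $S$ if the following hold on the neck: $g$ is the given metric, $\theta$ is a nonzero constant multiple of the area form of $S^2$, and $(g,\theta^+)$ is positive. The \emph{sign} of the pair is the sign of $[\theta]\cdot v$. Let $g^L$ be the metric on $X$ obtained by lengthening the interval factor of the neck by $L\ge0$.
\end{definition}

Adapted pairs of both signs exist, because $x\cdot v=1$. Those of one sign form a convex set. Note that $\mathcal E(g^L,\theta^+)$ does not depend on $L$.

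\begin{lemma}\label{long}
Fix $a$ and a compact family of adapted pairs of sign $\pm$. For all large $L$ and all pairs in the family, $(g^L,\theta^+)$ is an empty parameter in $\Pi_a^\pm$.
\end{lemma}

\begin{proof}
There is an $\epsilon>0$ such that every closed 2-form $\Omega$ satisfies
\begin{equation}\label{flux}
\|\Omega\|^2_{g^L}\ge\epsilon L\,([\Omega]\cdot v)^2 .
\end{equation}
To see this, apply the Cauchy--Schwarz inequality on each 2-sphere of the neck and integrate over the other two factors. Put $z=2\pi c_a+[\theta]$. Then $z\cdot v=[\theta]\cdot v$ is bounded away from $0$. For a solution, Lemma \ref{estimate} bounds $\|\Omega\|^2$ independently of $L$. This contradicts \eqref{flux} when $L$ is large.

To identify the chamber, suppose that the sign is $+$ and that $z\cdot[\omega_{g^L}]\le0$. The square of $z+\lambda v$ increases with $\lambda$, and $z+\lambda v\in\mathcal C$ for large $\lambda$. So for some $\lambda\ge0$ this class is orthogonal to $\omega_{g^L}$. Its harmonic representative $\Omega$ is then anti-self-dual, and $\|\Omega\|^2=-(z+\lambda v)^2\le-z^2$. Again this contradicts \eqref{flux} for large $L$. For the sign $-$, use $z-\lambda v$.
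\end{proof}

Say that $(g^L,\theta^+)$ is \emph{$S$-long} for $c_a$ if $(g,\theta)$ is adapted and the conclusion of Lemma \ref{long} holds for every length $L'\ge L$. By the lemma and convexity, any two $S$-long parameters of one sign are joined by a path of empty parameters in their chamber. A diffeomorphism that is the identity on the neck, fixes $v$ and takes $c_a$ to $c_b$ sends $S$-long parameters for $c_a$ to $S$-long parameters for $c_b$ of the same sign. In particular we have the following.

\begin{corollary}\label{fixsphere}
If $\psi\in\Gamma$ is the identity near an embedded sphere representing $v$, then $\Phi_a(\psi)=0$ for all $a$. \qed
\end{corollary}

Next we choose necks for $S_O$ and $S_K$. Call a connection $A$ \emph{small} for $g$ if $2|F_A^+|<s_g$ everywhere.

\begin{lemma}\label{model}
There is a metric $g_J$ of positive scalar curvature on $X$ with the following properties.
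\begin{enumerate}
\item It contains a neck for $S_J$ inside $N(S_J)$.
\item On a collar of $Y_J$ it is the product of an interval and a round metric.
\item For each $a$ and all large $L$, the determinant line of $c_a$ has a connection that is small for $g_J^L$ and flat on the collar of $Y_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the product metric on $S^1\times Y_J$, where $Y_J$ is round, and with $n-1$ copies of the Fubini--Study metric on $\CPb$. The surgery and the connected sums of Lemma \ref{surgery} have codimension at least $3$. The construction of Gromov and Lawson \cite{GL} performs them while keeping the scalar curvature positive. It changes the metrics only in arbitrarily small neighborhoods of the circle and of the points. The surgery inserts a product $D^2\times S^2$, in which $S^2$ is round and $D^2$ is cylindrical near its boundary. This gives (1) and (2).

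For (3) we prepare $\CPb$ before summing. Its K\"ahler form $\omega$ is anti-self-dual. Near the chosen point write $\omega=d\beta$ with $|\beta|=O(r)$, where $r$ is the distance to the point. Let $\chi$ be a cutoff function that equals $1$ near the point. Using a function of $\log r$, we can make $r|d\chi|$ as small as we like. The closed form $\omega-d(\chi\beta)$ vanishes near the point, and its self-dual part $-(d\chi\wedge\beta)^+$ is as small as we like. Perform the connected sum inside the ball where this form vanishes. A fixed multiple of the form then represents $e_i$.

The class $v$ is represented by the pullback to the neck of a compactly supported 2-form on the annulus with integral $1$. For $g_J^L$ this form can be chosen to have pointwise norm $O(1/L)$. Adding these forms with the appropriate coefficients gives the curvature of a connection as in (3).
\end{proof}

From now on the neck for $S_J$ is the one in Lemma \ref{model}. It lies in $N(S_J)$, so $t_J$ is the identity on it.

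\begin{definition}
Let $p_O$ and $p_K$ be $S_O$-long and $S_K$-long parameters for $c_a$, both of sign $\pm$. Put $m^\pm(a)=\sw_a(p_O,p_K)$. This does not depend on the choice of $p_O$ and $p_K$.
\end{definition}

\begin{proposition}\label{difference}
$\Phi_a(f)=m^+(a)-m^+(a-1)$.
\end{proposition}

\begin{proof}
Let $p_O$ and $p_K$ be long parameters of sign $+$ for $c_{a-1}$. Then $t_{O*}p_O$ is $S_O$-long for $c_a$ and $t_{K*}p_K$ is $S_K$-long for $c_a$. Since $f$ takes $t_{O*}p_O$ to $t_{K*}p_O$,
\begin{align*}
\Phi_a(f)&=\sw_a(t_{O*}p_O,\,t_{K*}p_K)+\sw_a(t_{K*}p_K,\,t_{K*}p_O)\\
&=m^+(a)+\sw_{a-1}(p_K,p_O)=m^+(a)-m^+(a-1).\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{ends}
$m^+(a)=0$ for $a\gg0$, and $m^-(a)=0$ for $a\ll0$.
\end{proposition}

\begin{proof}
Fix adapted pairs $(g_O,\theta_O)$ and $(g_K,\theta_K)$ of sign $\pm$. Join $(g_O^L,\theta_O)$ to $(g_K^L,\theta_K)$ by shortening the first neck, interpolating linearly, and lengthening the second neck. Along this path $\mathcal E(g,\theta^+)$ has a bound that is independent of $L$ and $a$. The classes $[\theta]$ fill a fixed segment on which $\pm[\theta]\cdot v>0$. For $z=2\pi c_a+[\theta]$ we have
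$$z^2=8\pi a\,[\theta]\cdot v+O(1),$$
which tends to $+\infty$ uniformly as $\pm a\to\infty$. For such $a$ the class $z$ lies in $\pm\mathcal C$, so the path lies in $\Pi_a^\pm$. By Lemma \ref{estimate} it is empty.
\end{proof}

\section{Crossing the wall}\label{wall}

Fix $a$. The purpose of this section is to prove the following.

\begin{proposition}\label{odd}
$m^+(a)-m^-(a)$ is odd.
\end{proposition}

For $\zeta\in S^1$ let $L_\zeta$ be the flat line bundle on $X$ with holonomy $\zeta$ along $C$. A metric $g$ and a connection $A$ give a circle of Dirac operators $D_{A,\zeta}$ of index $0$, obtained by twisting with $L_\zeta$. Their determinant lines form a complex line bundle over $S^1$. The homotopy classes of its trivializations form a $\BZ$-torsor $\mathcal T$. The pairs $(g,A)$ form a contractible space, so $\mathcal T$ does not depend on them.

An \emph{invertible loop} is a continuous family of invertible operators $D_{A,\zeta}+R_\zeta$ with $R_\zeta$ of finite rank. The determinant line of an invertible operator has a canonical generator. Deforming $R_\zeta$ to zero, we see that an invertible loop determines an element of $\mathcal T$. This element is unchanged by deformation through invertible loops. If $P_\zeta$ and $P'_\zeta$ are invertible loops with the same $(g,A)$, their difference in $\mathcal T$ is, up to sign, the winding number of $\det(P_\zeta^{-1}P'_\zeta)$.

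If $A$ is small for $g$, then every $D_{A,\zeta}$ is injective by the Weitzenb\"ock formula, and hence invertible. The small connections form a convex set. So a metric $g$ that has a small connection determines an element $\ft(g)\in\mathcal T$.

\begin{lemma}\label{crossing}
For large $L$, $\ m^+(a)-m^-(a)\equiv\ft(g_K^L)-\ft(g_O^L)\pmod 2$.
\end{lemma}

\begin{proof}
This is the wall crossing argument of \cite{LL} and \cite{MRS}. Choose $\theta_J$ so that $(g_J,\theta_J)$ is adapted of sign $+$, and scale it down until $(g_J,\theta_J^+)$ is positive on all of $X$. For large $L$ the segment
$$\lambda\mapsto(g_J^L,\lambda\theta_J^+),\qquad -1\le\lambda\le1,$$
joins $S_J$-long parameters of the two signs. It consists of positive parameters and crosses the wall once, transversely.

Take these two segments as the vertical sides of a square of parameters indexed by $(t,\lambda)\in[0,1]\times[-1,1]$. The wall and the chambers are contractible, so we can choose the square to be transverse to the wall and to meet it exactly where $\lambda=0$. Over $(t,0)$ the reducible solutions are the twists by $L_\zeta$ of one connection $A_t$. Thus they form an annulus. The connections $A_0$ and $A_1$ are small.

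Consider the blown-up moduli space over the square. Its points have $\phi=r\varphi$, where $r\ge0$, $\|\varphi\|=1$ and $D_A\varphi=0$. It is compact and has no points over the vertical sides. For a generic square it is cut out transversely, and so is a 1-manifold. At $r=0$ this uses that a change of $\eta$ by $d^+\beta$ moves $A_t$ by the arbitrary 1-form $i\beta$, together with unique continuation for $\varphi$.

The boundary of this 1-manifold has three parts. The parts over the top and the bottom of the square have $m^+(a)$ and $m^-(a)$ points modulo $2$. The part with $r=0$ consists of the points of the annulus where $D_{A_t,\zeta}$ has a kernel. By transversality these are simple zeros of the canonical section of the determinant line. On the two boundary circles of the annulus this section gives $\ft(g_O^L)$ and $\ft(g_K^L)$. So the number of its zeros is congruent to their difference.
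\end{proof}

To compare the two trivializations we use linear gluing, in the following form; see \cite[\S3.3]{Do}. Suppose that $g$ is a product and $A$ is flat on collars of some disjoint round homology spheres. Cut along these and attach cylindrical ends. The resulting Dirac operator $\hat D$ is Fredholm, and the index is additive under regluing. Let $R$ be an operator of finite rank with a smooth compactly supported integral kernel; all perturbations below are of this type. If $\hat D+R$ is invertible, then it stays invertible when some or all of the pairs of ends are reglued with sufficiently long collars and with any transition constants in $S^1$. The inverses are uniformly bounded, and all of this holds uniformly in compact families.

Let $Y$ be one of $\Sigma,Y_O,Y_K$, with a fixed round metric. Regard $L_\zeta$ as trivial off $Y$, with transition constant $\zeta$ across $Y$. Cut $X$ along $Y$ and choose $R$ so that $\hat D+R$ is invertible. For a long collar, $D_{A,\zeta}+R$ is an invertible loop. Let $\ft(Y)\in\mathcal T$ be its class. This does not depend on $(g,A,R)$. Indeed, the noninvertible operators have real codimension two among complex Fredholm operators of index $0$, so any two choices are joined by a path of choices.

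\begin{lemma}\label{same}
For large $L$, $\ \ft(g_J^L)=\ft(Y_J)$.
\end{lemma}

\begin{proof}
Take the connection of Lemma \ref{model}(3) and lengthen the collar of $Y_J$. The connection stays small, so all the $D_{A,\zeta}$ stay invertible. By the Weitzenb\"ock formula the limit $\hat D$ is injective. Its index is $0$, so we may define $\ft(Y_J)$ with $R=0$.
\end{proof}

Let $\ind(W_J)$ be the complex index of the Dirac operator for $c_a$ on $W_J$, with round cylindrical ends attached.

\begin{lemma}\label{two}
$\ft(Y_J)-\ft(\Sigma)=\pm\ind(W_J)$.
\end{lemma}

\begin{proof}
Cut $X$ along both $Y_J$ and $\Sigma$. One of the two pieces is $W_J$, and their indices add up to $0$. Call the pieces $Z$ and $Z'$, with indices $k\ge0$ and $-k$. Choose a perturbation $R_0$ that preserves the two pieces and makes $\hat D+R_0$ surjective on $Z$ and injective on $Z'$. Choose $R_1$ of rank $k$, from sections over $Z$ to sections over $Z'$, that induces an isomorphism from the kernel of $\hat D+R_0$ to its cokernel. Then $\hat D+R_0+\mu R_1$ is invertible for all $\mu\in S^1$.

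Reglue with long collars, using the constant $\zeta$ across $Y_J$ and $\xi$ across $\Sigma$. Call the resulting invertible operator $P(\zeta,\xi,\mu)$. It remains invertible as either collar becomes infinitely long. So $\zeta\mapsto P(\zeta,1,1)$ represents $\ft(Y_J)$ and $\zeta\mapsto P(1,\zeta,1)$ represents $\ft(\Sigma)$. The two descriptions of $L_\zeta$ are identified by multiplying by $\zeta^{\pm1}$ on $Z$. This commutes with $R_0$ and rescales $R_1$, so it turns $P(\zeta,1,1)$ into $P(1,\zeta,\zeta^{\pm1})$. It therefore suffices to show that, with $P=P(1,\zeta,1)$, the function
$$\det\bigl(P^{-1}P(1,\zeta,\mu)\bigr)=\det\bigl(1+(\mu-1)R_1P^{-1}|_{\operatorname{im}R_1}\bigr)$$
is uniformly close to $\mu^k$ when the collars are long.

Every element of $\operatorname{im}R_1$ is $R_1\varphi$ for some $\varphi$ in the kernel of $\hat D+R_0$. Cut $\varphi$ off far along the ends to get a section $\varphi'$ on $X$. Then $P\varphi'=R_1\varphi+o(1)$ as the collars grow. Since $P^{-1}$ is uniformly bounded, $R_1P^{-1}R_1\varphi=R_1\varphi+o(1)$. So $R_1P^{-1}$ tends to the identity on the $k$-dimensional space $\operatorname{im}R_1$, as required.
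\end{proof}

\begin{proof}[Proof of Proposition \ref{odd}]
By Lemmas \ref{crossing}, \ref{same} and \ref{two}, we must show that $\ind(W_K)-\ind(W_O)$ is odd. Cap off $\Sigma$ with a ball and $Y_J$ with a spin manifold $B_J$. Take $B_O$ to be a ball and $B_K$ to be the $E_8$ plumbing with the appropriate orientation, so that $\sigma(B_K)=\pm8$. Extend the spin$^c$ structure of $W_J$ by the spin structures of the caps. The Dirac operators on the caps are quaternionic linear, so their complex indices are even. Since $c_a\cdot x=2a+1$, additivity and the index theorem give
$$\ind(W_J)\equiv\frac{(2a+1)^2-1-\sigma(B_J)}{8}\pmod 2 .$$
The two values of the right side differ by $1$.
\end{proof}

\begin{theorem}\label{independent}
The sequences $(\Phi_a(f_k))_{a\in\BZ}$, for $k\in\BZ$, are linearly independent.
\end{theorem}

\begin{proof}
By Propositions \ref{ends} and \ref{odd}, $m^+(a)$ is zero for $a\gg0$ and odd for $a\ll0$. By Proposition \ref{difference} there is therefore a largest integer $a_0$ with $\Phi_{a_0}(f)\ne0$. Consider a nontrivial finite combination $\sum_k\lambda_k\Phi_a(f_k)$, and let $l$ be the largest index with $\lambda_l\ne0$. By \eqref{shift}, its value at $a=a_0+l$ is $\lambda_l\Phi_{a_0}(f)\ne0$.
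\end{proof}

\section{Exotic 3-balls and the Sch\"onflies problem}\label{balls}

\begin{theorem}\label{3spheres}
Let $w$ and $w'$ be words in the $f_k$. The non-separating 3-spheres $w(\Sigma)$ and $w'(\Sigma)$ are topologically isotopic in $X=\CP\#n\CPb\#(S^1\times S^3)$. If they are smoothly isotopic, then every $f_k$ has the same exponent sum in $w$ as in $w'$. The kernel of $\pi_0\Diff(X)\to\pi_0\Homeo(X)$ has abelianization of infinite rank.
\end{theorem}

\begin{proof}
The $f_k$ lie in the kernel by Proposition \ref{toptrivial}, and the kernel is contained in $\Gamma$. If the two spheres are isotopic, Proposition \ref{stabilizer} gives $\Phi_a(w^{-1}w')=0$ for all $a$. The last two assertions now follow from Theorem \ref{independent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Regard the $f_k$ as diffeomorphisms of $M$. Property (1) is Proposition \ref{toptrivial}. For (2), suppose that $w(\Delta_0)$ is isotopic to $w'(\Delta_0)$ fixing $U$. Shrink $N(U)=D^2\times S^2$ and straighten the isotopy near $U$, so that every ball in it meets each fiber $D^2$ in a radius. Each ball then meets $\partial V=S^1\times S^2$ in the graph of a map $S^2\to S^1$. These maps lift to a path of functions $S^2\to\BR$, the first and last of which are constant. Extend them to a path of functions on $B^3$, the first and last again constant. The corresponding graphs in $N(C)=S^1\times B^3$ close up the balls to an isotopy from $w(\Sigma)$ to $w'(\Sigma)$. Now apply Theorem \ref{3spheres}.
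\end{proof}

The next observation is implicit in \cite[\S9]{BG}.

\begin{proposition}\label{schoenflies}
If $S^4$ contains no exotic 3-ball, then the smooth Sch\"onflies conjecture is true.
\end{proposition}

\begin{proof}
Let $B$ be a closed complementary region of a 3-sphere in $S^4$. Move $B$ off $\Delta_0$ and let $\Delta_1$ be the result of tubing $\Delta_0$ to $\partial B$. By Brown's theorem \cite{Br}, $B$ is a topological ball, so $\Delta_1$ is topologically isotopic to $\Delta_0$ fixing $U$. By hypothesis it is then smoothly isotopic to $\Delta_0$. Lift the isotopy to the universal cover $\BR\times B^3$ of the exterior of $U$. It shows that the region between a lift of $\Delta_1$ and any distant lift of $\Delta_0$ is a standard 4-ball. On one side this region is $B^4\natural B\cong B$.
\end{proof}

\begin{remark}\label{blind}
Every knotted 3-ball in $S^4$ is, up to isotopy, the image of $\Delta_0$ under a diffeomorphism of $S^1\times B^3$ that fixes the boundary \cite[\S3]{BG}. Such a diffeomorphism can be made the identity on a small ball and then extended over $X$ by the identity on the summand $M$. That summand contains a sphere representing $v$. By Corollary \ref{fixsphere}, all the $\Phi_a$ vanish on the extension. So these invariants cannot detect a knotted ball in $S^4$.
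\end{remark}

\section{More Applications}\label{apps}

Throughout this section $M=\CP\#n\CPb$ with $n\ge3$, and $X=M\#(S^1\times S^3)$.

\begin{theorem}
The 2-spheres $f^j(S_O)\subset X$, $j\in\BZ$, are topologically isotopic and pairwise not smoothly isotopic.
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{toptrivial}. Suppose that $f^j(S_O)$ is isotopic to $S_O$. Since $f^j$ fixes $v$, after an isotopy it preserves $S_O$ and its orientation. The group $\Diff^+(S^2)$ and the space of maps $S^2\to SO(2)$ are connected, so a further isotopy makes $f^j$ the identity near $S_O$. Corollary \ref{fixsphere} and Theorem \ref{independent} then force $j=0$.
\end{proof}

Let $\Emb^{\mathrm{Top}}(S^2,M)$ be the space of locally flat embeddings, with the compact-open topology.

\begin{theorem}
With the unknot as basepoint, the homomorphism
$$\pi_1\Emb(S^2,M)\to\pi_1\Emb^{\mathrm{Top}}(S^2,M)$$
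has infinite kernel.
\end{theorem}

\begin{proof}
We slice the balls as in \cite[\S3]{BG}. Let $b_t:B^3\to\Delta_0$, $0\le t\le1$, be a path of embeddings such that $b_0$ is a diffeomorphism and $b_1$ has image in $N(U)$. For a homeomorphism $\psi$ of $M$ that fixes $N(U)$ pointwise, let $\ell_\psi$ be the loop given by $b_t|_{S^2}$ followed by $\psi b_{1-t}|_{S^2}$. It depends continuously on $\psi$ and is null-homotopic when $\psi$ is the identity. By Theorem \ref{main}(1), the loops $\ell_{f^j}$ lie in the kernel.

The restriction map $\Emb(B^3,M)\to\Emb(S^2,M)$ has the homotopy lifting property, and $\ell_{f^j}$ lifts to a path from $b_0$ to $f^jb_0$. So if $\ell_{f^i}$ and $\ell_{f^j}$ are smoothly homotopic, then $f^i(\Delta_0)$ and $f^j(\Delta_0)$ are isotopic fixing $U$. By Theorem \ref{main}(2), $i=j$.
\end{proof}

\section{Conjectures and Questions}\label{questions}

\begin{question}
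Is there an exotic 3-ball in $S^4$? Is there one in $\CP$ or in $S^2\times S^2$?
\end{question}

The hypothesis $n\ge3$ was used only in Proposition \ref{toptrivial}. All the smooth arguments work for $n=2$.

\begin{conjecture}
Theorem \ref{main} also holds for $\CP\#2\CPb$.
\end{conjecture}

The balls of \cite{BG} become standard in a finite cyclic branched cover, whereas a ball coming from a counterexample to the Sch\"onflies conjecture would not.

\begin{question}
Does $f(\Delta_0)$ lift to a ball isotopic to a lift of $\Delta_0$ in some finite cyclic cover of $M$ branched along $U$?
\end{question}

\begin{question}
Is $f$ isotopic to the identity as a diffeomorphism of the rational surface $M$, if $U$ is allowed to move?
\end{question}

\end{document}
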